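\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\title[Non-radial self-similar blow-up]{Non-radial self-similar blow-up for the supercritical nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{quote}
\textbf{Abstract}: We show that self-similar collapse in the focusing nonlinear Schr\"odinger equation need not be radial. In every dimension $d\ge2$, and for every exponent slightly above the mass critical one, there are finite energy self-similar profiles whose modulus has no continuous symmetry. They consist of ground states at the vertices of a prescribed regular polygon, Platonic solid or regular polytope. Each profile is the blow-up limit of a solution with smooth, compactly supported initial data.
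\end{quote}

\section{Introduction}

\noindent This paper concerns the equation
\begin{equation}\label{nls}
i\partial_tu+\Delta u+|u|^{p-1}u=0,\qquad x\in\R^d,\quad d\ge2,
\end{equation}
when the critical index $s=\frac d2-\frac2{p-1}$ lies in $(0,1)$. The endpoint $s=0$ corresponds to the mass critical exponent $p_*=1+\frac4d$. The equation is locally well posed in $H^1$, and it conserves the mass and the energy
\[
\mathcal E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int|u|^{p+1};
\]
see \cite{Caz}. A self-similar blow-up solution has the form
\begin{equation}\label{ss}
u(t,x)=e^{i\tau}\lambda^{-\frac2{p-1}}\Psi\Big(\frac x\lambda\Big),\qquad \lambda=\sqrt{1-2bt}=e^{-b\tau},
\end{equation}
where $b>0$ and the profile $\Psi$ solves
\begin{equation}\label{prof}
\Delta\Psi-\Psi+ib\Big(\frac2{p-1}\Psi+y\cdot\nabla\Psi\Big)+|\Psi|^{p-1}\Psi=0.
\end{equation}
We say that $\Psi$ has \emph{finite energy} if $\Psi\in L^{p+1}$ and $\nabla\Psi\in L^2$. By conservation of energy, only such profiles can be $L^{p+1}$ limits of rescaled $H^1$ solutions. The small self-similar solutions of Cazenave and Weissler \cite{CW} are not of this kind.

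Finite energy profiles were long predicted on numerical and formal grounds \cite{BCR,SS}. Kopell and Landman \cite{KL} and Rottsch\"afer and Kaper \cite{RK} constructed them for the radial cubic equation, with the dimension treated as a real parameter close to $2$. For $p$ slightly above $p_*$, Merle, Rapha\"el and Szeftel \cite{MRS} found a stable regime of blow-up at the self-similar rate. Bahri, Martel and Rapha\"el \cite{BMR} then constructed an exact profile close to the ground state, and Li \cite{Li1,Li2} established its asymptotic stability for $d\le10$. Away from $p_*$, and in particular for $d=p=3$, profiles were obtained with computer assistance by Donninger and Sch\"orkhuber \cite{DS} and by Dahne and Figueras \cite{DF}; see also \cite{DL}.

All these profiles are radial and come from an ordinary differential equation. Moreover, in the simulations of Landman, Papanicolaou, Sulem, Sulem and Wang \cite{LPSSW}, anisotropic data become isotropic as they collapse. The non-radial singularities of \cite{HR,Zw}, and those of Martel and Rapha\"el \cite{MR} in the mass critical case, are not self-similar. One is led to ask whether self-similar collapse is always radial. Chapman, Kavousanakis, Charalampidis, Kevrekidis and Kevrekidis \cite{CKCKK} recently gave numerical evidence that it is not. For $d=2$ they computed many branches of multi-peaked profiles, whose peaks move apart as $p\downarrow p_*$. As far as we know, the existence of a finite energy profile with non-radial modulus has not been proved for any $d\ge2$ and any $p$.

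We prove it here for all $d\ge2$ and all $p$ slightly above $p_*$. We also show that the new profiles describe singularities of solutions with $C_c^\infty$ data. The peaks sit at the vertices of a regular configuration, for instance a tetrahedron in $\R^3$. Their mutual attraction is balanced by a repulsive harmonic potential which comes from the self-similar variables.

We work with functions that share the symmetries of the configuration. This way of shrinking the approximate kernel was used for polygons by Wei and Yan \cite{WY} and in \cite{MR}, and for Platonic solids by Gui and Hu \cite{GH}. A Lyapunov--Schmidt construction of self-similar profiles was carried out by Koch \cite{Ko} for the generalized KdV equation. As noted in \cite{BMR}, the difficulty with such an approach for \eqref{nls} is that $s$ is exponentially small in $1/b$. Even the sign of $s$ is invisible at every order in $b$. We first solve the problem with polynomial accuracy, replacing $s$ by a free parameter. We then determine this parameter from an exact identity for the outgoing flux of mass.

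The results are stated in Section 2. The ansatz is estimated in Section 3, and the linear theory is developed in Section 4. Section 5 leaves two scalar equations, which Section 6 solves together with the relation between $s$ and $b$. Section 7 treats the Cauchy problem and shows that the profiles have zero energy.

\section{Main Results and Preliminaries}

\noindent We begin with notation. Put
\[
q=p+1,\quad q'=\frac qp,\quad \kappa=\frac d2-\frac dq,\quad \nu=\min\Big\{1,\frac4d\Big\},\quad\gamma=\frac2{d+2}.
\]
Fix $p_1>p_*$ such that $\kappa<1$ for $p\in[p_*,p_1]$. For these $p$,
\begin{equation}\label{expo}
\kappa\ge\tfrac12,\qquad 1-\kappa\le\gamma<\tfrac34\nu,\qquad\nu\le p-1 .
\end{equation}
We write $\norm{\cdot}_r$ for the $L^r$ norm, $\langle u,v\rangle=\re\int u\bar v$ and $\langle y\rangle=(1+|y|^2)^{1/2}$. Let $f(v)=|v|^{p-1}v$, and let $f'(v)$ be its real differential. For $u,v$ in a bounded subset of $L^q$, H\"older's inequality gives
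\begin{equation}\label{hold}
\norm{(f'(u)-f'(v))w}_{q'}\le C\norm{u-v}_q^\nu\norm w_q .
\end{equation}

Let $Q$ be the unique positive radial $H^1$ solution of $\Delta Q-Q+Q^p=0$. We use the following classical facts \cite{CGNT,Kw,We}. The function $Q$ is smooth, radially decreasing and depends continuously on $p$. Uniformly in $p\in[p_*,p_1]$,
\begin{equation}\label{Q}
|\nabla Q|\le CQ,\qquad Q(r)\asymp-Q'(r)\asymp r^{-\frac{d-1}2}e^{-r}\quad(r\ge1).
\end{equation}
The kernel of $1-\Delta-f'(Q)$ in $H^1(\R^d;\mathbb C)$ is the real span of $iQ$ and $\partial_1Q,\dots,\partial_dQ$.

Let $\Sigma=\{\xi_1,\dots,\xi_K\}\subset\mathbb S^{d-1}$ with $K\ge2$, and let $G$ be the group of orthogonal maps preserving $\Sigma$. We call $\Sigma$ \emph{regular} if $G$ is transitive on $\Sigma$ and the stabilizer of $\xi_1$ fixes no vectors other than the multiples of $\xi_1$. In that case $\sum_j\xi_j=0$. We set $m=\min_{j\ne k}|\xi_j-\xi_k|$.

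\begin{theorem}\label{main}
Let $d\ge2$ and let $\Sigma$ be regular. There is $\epsilon_0>0$ with the following property. For every $p\in(p_*,p_*+\epsilon_0)$ there are $b,z>0$ and a $G$-invariant finite energy solution $\Psi\in C^2(\R^d)$ of \eqref{prof} such that $\mathcal E(\Psi)=0$ and
\[
\Big\lVert e^{ib|y|^2/4}\Psi-\sum_{j=1}^KQ(\cdot-z\xi_j)\Big\rVert_{p+1}\le b .
\]
As $p\downarrow p_*$,
\[
b=\frac{\pi+o(1)}{\ln(1/s)},\qquad z=\Big(\frac2m+o(1)\Big)\ln\ln\frac1s .
\]
The function $|\Psi|$ is not radial about any point. If $\Sigma$ spans $\R^d$, the group of isometries of $\R^d$ preserving $|\Psi|$ is exactly the finite group $G$.
\end{theorem}

\begin{theorem}\label{dyn}
Let $p,b,\Psi$ be given by Theorem \ref{main}. There is $u_0\in C_c^\infty(\R^d)$ such that the $H^1$ solution of \eqref{nls} with $u(0)=u_0$ blows up at $T=\frac1{2b}$ and, with $\lambda,\tau$ as in \eqref{ss}, the function $v(\tau,y)=e^{-i\tau}\lambda^{\frac2{p-1}}u(t,\lambda y)$ satisfies
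\[
\norm{v(\tau)-\Psi}_{p+1}+\norm{\nabla v(\tau)-\nabla\Psi}_2\to0\qquad\text{as }t\uparrow T .
\]
\end{theorem}

For the proof we set $P=e^{ib|y|^2/4}\Psi$. Equation \eqref{prof} becomes
\begin{equation}\label{P}
A_\sigma P=f(P),\qquad A_\sigma=1-\Delta-U,\qquad U=\frac{b^2}4|y|^2-ib\sigma,
\end{equation}
with $\sigma=s$. As in \cite{BMR}, we let $\sigma$ be independent of $p$ and impose $\sigma=s$ only at the end. For given $b$, the two unknowns of the reduced problem are $z$ and $\sigma$.

\begin{remark}
The vertex set of any regular polytope of dimension at most $d$, centred at the origin, is regular. The regular simplex gives a profile without continuous symmetry in each dimension. Regular $K$-gons show that the number of different non-radial profiles tends to infinity as $p\downarrow p_*$.
\end{remark}

\begin{remark}
The method needs $s$ to be small, so it does not reach the case $d=p=3$. We make no claim of stability, and the theorems do not conflict with the simulations in \cite{LPSSW}.
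\end{remark}

\section{Approximate Solution}

\noindent In Sections 3--6, $b>0$ is small, $\ell=\ln\frac1b$, and
\begin{equation}\label{par}
p\in[p_*,p_1],\qquad|\sigma|\le b,\qquad|mz-2\ell|\le\sqrt\ell .
\end{equation}
Thus $e^{-mz}=b^{2+o(1)}$ and $|U|\le b^2\langle y\rangle^2$. Constants, and terms $o(\cdot)$ as $b\to0$, are uniform in the range \eqref{par}. Define
\[
Q_j=Q(\cdot-z\xi_j),\qquad W=\sum_jQ_j,\qquad D=W^p-\sum_jQ_j^p\ge0 .
\]
The error of the ansatz $W$ is
\[
E=f(W)-A_\sigma W=D+UW .
\]
The $G$-invariant part of the approximate kernel of $L=1-\Delta-f'(W)$ is spanned by
\[
Y_1=\sum_j\xi_j\cdot\nabla Q_j,\qquad Y_2=iW .
\]
Note that $\langle Y_1,Y_2\rangle=0$. We have $LY_1=-p\sum_j(W^{p-1}-Q_j^{p-1})\,\xi_j\cdot\nabla Q_j$ and $LY_2=-iD$. Hence \eqref{Q} gives
\begin{equation}\label{LY}
|Y_i|\le CW,\qquad|LY_i|\le CD,\qquad i=1,2 .
\end{equation}

\begin{lemma}\label{err}
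We have
\begin{gather}
\norm D_{q'}+\norm{\langle y\rangle^2E}_{q'}+\norm E_\infty\le b^{1+\nu+o(1)},\label{E0}\\
\langle E,Y_1\rangle=K\Big(I(z)-\frac{b^2z}4\norm Q_2^2\Big)+o(b^2),\qquad
\langle E,Y_2\rangle=-b\sigma\norm W_2^2,\label{E1}
\end{gather}
where $I(z)\asymp\ell^{-\frac{d-1}2}e^{-mz}$.
\end{lemma}

\begin{proof}
For $j\ne k$ we have $Q_jQ_k\le Ce^{-\max\{mz,\,2|y|-2z\}}$. So for fixed $a>0$,
\begin{equation}\label{prod}
\norm{\langle y\rangle^2(Q_jQ_k)^a}_r\le b^{2a+o(1)},\qquad1\le r\le\infty .
\end{equation}
Let $\Omega_j$ be the set where $Q_j=\max_kQ_k$, and let $Z_j=W-Q_j$. On $\Omega_j$ we have $Z_j\le KQ_j$, and therefore
\[
D\le CQ_j^{p-1}Z_j\le C(Q_jZ_j)^{\frac{1+\nu}2}.
\]
The term $UW$ contributes $O(b^2\ell^4)$ to the norms in \eqref{E0}. This proves \eqref{E0}. The formula for $\langle E,Y_2\rangle$ is immediate.

By symmetry, $\langle E,Y_1\rangle=K\langle E,\xi_1\cdot\nabla Q_1\rangle$. Integration by parts and \eqref{prod} give
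\[
\langle UW,\xi_1\cdot\nabla Q_1\rangle=-\tfrac14b^2z\norm Q_2^2+o(b^2).
\]
Next, on every $\Omega_j$,
\[
|D-pQ_1^{p-1}Z_1|\,Q_1\le C(Q_j^{p-1}Z_j^2+Q_jZ_j^p)\le C(Q_jZ_j)^{1+\frac\nu2}.
\]
For $j=1$ the first inequality is Taylor's formula. For $j\neq1$ it follows from $Q_1\le Z_j$ and $Z_1\le KQ_j$. By \eqref{prod} and another integration by parts, $\langle D,\xi_1\cdot\nabla Q_1\rangle=I(z)+o(b^2)$, where
\[
I(z)=-\sum_{k\ne1}\int Q_1^p\,\xi_1\cdot\nabla Q_k=-\sum_{k\ne1}\frac{|\xi_1-\xi_k|}2J'(z|\xi_1-\xi_k|)
\]
and $J(r)=\int Q^p(y)Q(y+re_1)\,dy$.

It remains to see that $-J'(r)\asymp Q(r)$ for large $r$. The integrand of $-J'(r)$ is $-Q^p(y)\partial_1Q(y+re_1)$. By \eqref{Q}, its modulus is at most $CQ(r)\langle y\rangle^de^{-(p-1)|y|}$. It is positive for $|y|\le r/2$, and it is comparable to $Q(r)$ for $|y|\le1$. The claim follows.
\end{proof}

\section{The Linearized Operator}

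\noindent We first choose the inverse of $A_\sigma$ that produces outgoing waves. For $\tau\in\R$, let $\lambda$ and $t$ be as in \eqref{ss}, and put
\begin{equation}\label{S}
S(\tau)F(y)=e^{ib|y|^2/4}e^{-i\tau}\lambda^{\frac d2-\sigma}\big[e^{it\Delta}(e^{-ib|\cdot|^2/4}F)\big](\lambda y).
\end{equation}
This is a group on the Schwartz space, and differentiation shows that $\partial_\tau S=-iA_\sigma S$. The dispersive estimate $\norm{e^{it\Delta}}_{q'\to q}\le|t|^{-\kappa}$ gives
\begin{equation}\label{disp}
\norm{S(\tau)}_{q'\to q}\le\lambda^{\kappa-\sigma}|t|^{-\kappa}=e^{b\sigma\tau}\Big(\frac b{|\sinh b\tau|}\Big)^\kappa .
\end{equation}
Since $|\sigma|\le\frac14$ and $\frac12\le\kappa<1$, we can define
\[
R_\sigma F=i\int_0^\infty S(\tau)F\,d\tau\in L^q,\qquad F\in L^{q'}.
\]
The propagator \eqref{S} appears in Carles \cite{Ca}, and these extended resolvents were used by Li \cite{Li1}. We write $\mathcal G=(1-\Delta)^{-1}$. This operator is bounded from $L^{q'}$ to $H^1\subset L^q$.

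\begin{lemma}\label{res}
The operator $R_\sigma:L^{q'}\to L^q$ commutes with orthogonal maps, is strongly continuous in $(b,\sigma)$, and satisfies
\begin{equation}\label{R}
\norm{R_\sigma}_{q'\to q}+\norm{\partial_\sigma R_\sigma}_{q'\to q}\le Cb^{-\gamma}.
\end{equation}
We have $A_\sigma R_\sigma F=F$ in distributions, and $R_\sigma A_\sigma\psi=\psi$ whenever $\psi\in W^{2,q'}$ and $|y|^2\psi\in L^{q'}$. Finally,
\begin{equation}\label{RG}
\norm{(R_\sigma-\mathcal G)F}_q\le Cb^{2-\gamma}\norm{\langle y\rangle^2F}_{q'} .
\end{equation}
\end{lemma}

\begin{proof}
We have $\partial_\sigma S=b\tau S$. Integrating \eqref{disp} therefore bounds both norms in \eqref{R} by $Cb^{\kappa-1}\le Cb^{-\gamma}$. For Schwartz functions, continuity follows by dominated convergence, and the two identities follow by integrating $\partial_\tau S=-iA_\sigma S=-iSA_\sigma$. The general case follows by density.

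Let $\psi=\mathcal GF$. The kernel of $\mathcal G$ is integrable and decays exponentially, so $\norm{\langle y\rangle^2\psi}_{q'}\le C\norm{\langle y\rangle^2F}_{q'}$. Now $\psi=R_\sigma A_\sigma\psi=R_\sigma F-R_\sigma(U\psi)$, which gives \eqref{RG}.
\end{proof}

By \eqref{RG}, it will be enough to invert the linearization with $\mathcal G$ in place of $R_\sigma$. Let $L^q_G$ be the space of $G$-invariant functions in $L^q$. For $c\in\R^2$ write $c\cdot Y=c_1Y_1+c_2Y_2$. On $L_G^q\times\R^2$ consider
\[
\mathcal M(\phi,c)=\big(\phi-\mathcal G[f'(W)\phi+c\cdot Y],\ \langle\phi,Y_1\rangle,\ \langle\phi,Y_2\rangle\big).
\]

\begin{proposition}\label{lin}
For small $b$, the operator $\mathcal M$ is invertible and $\norm{\mathcal M^{-1}}\le C$.
\end{proposition}

\begin{proof}
Since $\mathcal M$ is a compact perturbation of the identity, an a priori estimate suffices. Suppose that it fails along a sequence of parameters with $b\to0$, whose index we omit. Then $\norm\phi_q+|c|=1$ and $\mathcal M(\phi,c)\to0$, and we may assume that $p$ and $c$ converge.

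The functions $\psi=\mathcal G[f'(W)\phi+c\cdot Y]$ are bounded in $H^1$, and $\norm{\psi-\phi}_q\to0$. Along a subsequence, $\psi(\cdot+z\xi_1)$ converges weakly in $H^1$ and strongly in $L^{p_1+1}_{\rm loc}$ to a solution of
\[
(1-\Delta-f'(Q))\psi_\infty=c_1^\infty\,\xi_1\cdot\nabla Q+c_2^\infty\,iQ .
\]
The right side belongs to the kernel of the symmetric operator on the left. So $c^\infty=0$ and $\psi_\infty=a\cdot\nabla Q+i\alpha Q$ with $a\in\R^d$, $\alpha\in\R$. Since $\psi_\infty$ is invariant under the stabilizer of $\xi_1$, the vector $a$ is a multiple of $\xi_1$.

By symmetry, $\langle\psi,Y_1\rangle=K\langle\psi,\xi_1\cdot\nabla Q_1\rangle$ and $\langle\psi,Y_2\rangle=K\langle\psi,iQ_1\rangle$. Both tend to zero, so $\psi_\infty=0$. The same holds near every $z\xi_j$. The decay of $Q$ then gives $\norm{f'(W)\phi}_{q'}\to0$. Hence $\psi\to0$ in $H^1$ and $\norm\phi_q+|c|\to0$, a contradiction.
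\end{proof}

\section{Reduction to Two Dimensions}

\noindent We look for $\phi\in L^q_G$ and $c\in\R^2$ such that
\begin{equation}\label{proj}
W+\phi=R_\sigma[f(W+\phi)+c\cdot Y],\qquad\langle\phi,Y_1\rangle=\langle\phi,Y_2\rangle=0 .
\end{equation}
Put $\eta=b^{1+\frac34\nu}$ and $N(\phi)=f(W+\phi)-f(W)-f'(W)\phi$.

\begin{lemma}\label{fix}
For small $b$, problem \eqref{proj} has exactly one solution with $\norm\phi_q+|c|\le\eta$. For fixed $p$, it depends continuously on $(b,z,\sigma)$.
\end{lemma}

\begin{proof}
Since $W=R_\sigma A_\sigma W$, the problem is equivalent to
\[
(\phi,c)=\mathcal M^{-1}\Big(R_\sigma E+R_\sigma N(\phi)+(R_\sigma-\mathcal G)[f'(W)\phi+c\cdot Y],\,0,\,0\Big).
\]
By \eqref{E0} and \eqref{RG}, $\norm{R_\sigma E}_q=o(\eta)$. On the ball of radius $\eta$, the map $R_\sigma N$ has Lipschitz constant at most $Cb^{-\gamma}\eta^\nu$, by \eqref{hold} and \eqref{R}. This tends to zero because $\nu>\gamma$. The last term is linear in $(\phi,c)$, with norm at most $Cb^{2-\gamma}\ell^2$ by \eqref{RG}.

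Hence the right side is a contraction of the ball, and its fixed point has norm $o(\eta)$. For fixed $(\phi,c)$ the right side is continuous in the parameters, and so the fixed point is continuous too.
\end{proof}

Write $mz=2\ell+t_1\sqrt\ell$ and $\sigma=t_2b$, with $(t_1,t_2)\in[-1,1]^2$.

\begin{lemma}\label{sign}
For small $b$ and $i=1,2$, we have $t_ic_i>0$ whenever $|t_i|=1$.
\end{lemma}

\begin{proof}
Applying $A_\sigma$ to \eqref{proj} gives $L\phi-U\phi=E+N(\phi)+c\cdot Y$. Testing with $Y_i$,
\[
c_i\norm{Y_i}_2^2=-\langle E,Y_i\rangle+\langle\phi,LY_i\rangle-\langle U\phi,Y_i\rangle-\langle N(\phi),Y_i\rangle .
\]
By \eqref{LY} and \eqref{E0}, the second and third terms are $O(\eta^2)$. Distinguishing the cases $|\phi|\le W/2$ and $|\phi|>W/2$, we find
\[
|N(\phi)|W\le C(W^{p-1}|\phi|^2+|\phi|^{p+1}).
\]
So the fourth term is also $O(\eta^2)=o(b^2)$. By \eqref{E1},
\[
c_1\norm{Y_1}_2^2=K\Big(\frac{b^2z}4\norm Q_2^2-I(z)\Big)+o(b^2),\qquad c_2=t_2b^2+o(b^2).
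\]
Here $z\asymp\ell$ and $I(z)\asymp b^2\ell^{-\frac{d-1}2}e^{-t_1\sqrt\ell}$, which gives the stated signs.
\end{proof}

\section{Solving the Reduced Problem}

\noindent Lemma \ref{sign} produces zeros of $c$ for each small $b$. To reach $\sigma=s$, we need the sign and the size of $\sigma$ at such a zero. Fix $\delta>0$, put $\beta=1-\delta$, and assume that $\delta$ is so small that
\begin{equation}\label{del}
p_*\beta^2>1,\qquad p_*(\pi-8\delta)>\pi,\qquad\pi-9\delta>3 .
\end{equation}
In this section, constants and the smallness of $b$ may depend on $\delta$.

\begin{proposition}\label{law}
If $b$ is small and $c=0$, then
\[
e^{-\pi/b}\le\sigma\le e^{-(\pi-9\delta)/b}.
\]
\end{proposition}

The proof needs two lemmas. Assume that $c=0$, and let $P=W+\phi$. Then $P=R_\sigma f(P)$, so $P$ solves \eqref{P}. This is a linear equation with potential $1-U-|P|^{p-1}$. On unit balls inside $\{|y|\le3/b\}$ the potential is bounded in $L^{q/(p-1)}$, and $\frac q{p-1}>\frac d2$ because $\kappa<1$. Elliptic regularity gives $P\in C^2(\R^d)$ and
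\begin{equation}\label{loc}
|P(y)|+|\nabla P(y)|\le C\norm P_{L^q(B(y,1))},\qquad|\phi(y)|\le Cb\qquad(|y|\le2/b).
\end{equation}
For the second bound we used $|\Delta\phi|\le C|\phi|+|E|$ and \eqref{E0}. Set
\[
V(r)=1-\frac{b^2r^2}4,\qquad\theta(r)=\int_0^r\sqrt V\qquad(0\le r\le2/b),
\]
\[
\rho=z+\sqrt\ell,\qquad r_1=\frac{2-\delta}b,\qquad r_2=\frac{2-2\delta}b .
\]
Then $\theta(2/b)=\frac\pi{2b}$. On $[0,r_1]$ we have $\delta/2\le V\le1$ and $|\theta''|\le Cb$. Let $0\le\chi\le1$ be a radial cut-off with bounded derivatives, equal to $1$ for $|y|\le r_2$ and to $0$ for $|y|\ge r_2+1$.

\begin{lemma}\label{agm}
Let $\mu=\sup\{|P(y)|:\ r_2-2\le|y|\le r_2+2\}$. Then
\begin{gather}
|P(y)|\le Ce^{-\sqrt\ell}e^{-\beta(\theta(|y|)-\theta(\rho))}\qquad(\rho\le|y|\le r_2+1),\label{dec}\\
\mu+\norm P_{L^q(|y|\ge r_2)}\le e^{-(\frac\pi2-4\delta)/b}.\label{out}
\end{gather}
\end{lemma}

\begin{proof}
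On the annulus $\rho\le r=|y|\le r_1$ we have $|P|\le Ce^{-\sqrt\ell}$, by \eqref{loc}. There Kato's inequality gives
\[
\Delta|P|\ge(V-|P|^{p-1})|P|\ge\beta V|P|,
\]
while
\[
\Delta e^{\pm\beta\theta}=\big(\beta^2V+O(b+\ell^{-1})\big)e^{\pm\beta\theta}\le\beta Ve^{\pm\beta\theta}.
\]
Let $M=\max_{|y|=r_1}|P|$. By the maximum principle on the annulus,
\begin{equation}\label{bar}
|P(y)|\le Ce^{-\sqrt\ell}e^{-\beta(\theta(r)-\theta(\rho))}+Me^{-\beta(\theta(r_1)-\theta(r))}.
\end{equation}

To estimate $M$, subtract $\chi P=R_\sigma A_\sigma(\chi P)$ from $P=R_\sigma f(P)$:
\[
(1-\chi)P=R_\sigma\big[|P|^{p-1}(1-\chi)P+2\nabla\chi\cdot\nabla P+P\Delta\chi\big].
\]
We have $\norm P_{L^q(|y|\ge r_2)}\le Cb$. By \eqref{R}, the first term on the right has norm at most $Cb^{\nu-\gamma}\norm{(1-\chi)P}_q$ and can be absorbed. Using \eqref{loc} for the other terms, and then for $M$, we obtain
\begin{equation}\label{Mmu}
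M+\norm P_{L^q(|y|\ge r_2)}\le b^{-C}\mu .
\end{equation}
For $r\le r_2+2$, the last term of \eqref{bar} is therefore at most $b^{-C}e^{-1/(Cb)}\mu\le\mu/2$. It follows that
\[
\mu\le Ce^{-\sqrt\ell}e^{-\beta(\theta(r_2)-\theta(\rho))},
\]
and then \eqref{bar} gives \eqref{dec}. Finally, $\theta(\rho)\le C\ell$ and $\theta(r_2)\ge(\frac\pi2-2\delta)/b$. Since $\beta(\frac\pi2-2\delta)>\frac\pi2-4\delta$, \eqref{out} follows from \eqref{Mmu}.
\end{proof}

The second lemma is linear. It bounds the outgoing flux
\[
B(F)=\im\int(R_0F)\,\bar F,\qquad F\in L^{q'},
\]
from below by the flux in the radial mode. Let $h$ be the smooth radial solution of $\Delta h=(1-\frac{b^2}4|y|^2)h$ with $h(0)=1$.

\begin{lemma}\label{flux}
The form $B$ is nonnegative. Thus $\sqrt B$ is a seminorm, and $B(F)\le Cb^{-\gamma}\norm F_{q'}^2$. If $F$ has compact support, then
\[
B(F)\ge C^{-1}e^{-\pi/b}\Big|\int hF\Big|^2 .
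\]
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{R}. By density we may assume that $F\in C_c^\infty$. Take $\sigma=0$ in \eqref{S}, so that $S$ is a unitary group on $L^2$. Then
\[
B(F)=\frac12\int_{\R}\int(S(\tau)F)\,\bar F\,dy\,d\tau .
\]
Let $\mathcal TF(\zeta)$ be $e^{-i|\zeta|^2/(2b)}$ times the unitary Fourier transform of $e^{-ib|y|^2/4}F$. By \eqref{S},
\begin{equation}\label{dil}
\mathcal TS(\tau)F(\zeta)=e^{-i\tau}e^{bd\tau/2}\,\mathcal TF(e^{b\tau}\zeta).
\end{equation}
Put $a=\frac d2-\frac ib$. We use Plancherel's theorem, polar coordinates, the substitution $r=e^{b\tau}|\zeta|$ and then the Cauchy--Schwarz inequality:
\[
B(F)=\frac1{2b}\int_{\mathbb S^{d-1}}\Big|\int_0^\infty r^{a-1}\mathcal TF(r\omega)\,dr\Big|^2d\omega\ge\frac{|\Lambda(F)|^2}{2b|\mathbb S^{d-1}|},
\]
where $\Lambda(F)=\int|\zeta|^{a-d}\,\mathcal TF(\zeta)\,d\zeta$.

The tempered distribution $\Lambda$ is radial. By \eqref{dil} it is invariant under $S(\tau)$, so $A_0\Lambda=0$. By elliptic regularity, $\Lambda=kh$ for some $k\in\mathbb C$. To compute $k$, test with $e^{ib|y|^2/4}(4\pi\varepsilon)^{-d/2}e^{-|y|^2/(4\varepsilon)}$ and let $\varepsilon\downarrow0$:
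\[
k=C_d\lim_{\varepsilon\downarrow0}\int_0^\infty r^{a-1}e^{-(\varepsilon+\frac i{2b})r^2}dr=\frac{C_d}2\,\Gamma\Big(\frac a2\Big)(2b)^{a/2}e^{-i\pi a/4},
\]
where $C_d=(2\pi)^{-d/2}|\mathbb S^{d-1}|$. Here $|e^{-i\pi a/4}|=e^{-\pi/(4b)}$. Stirling's formula gives $|\Gamma(a/2)|\asymp b^{\frac12-\frac d4}e^{-\pi/(4b)}$. Thus $|k|^2\asymp be^{-\pi/b}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{law}]
Multiply \eqref{P} by $\chi\bar P$, integrate and take imaginary parts:
\[
b\sigma\int\chi|P|^2=-\im\int\bar P\,\nabla\chi\cdot\nabla P .
\]
Hence $|\sigma|\le b^{-C}\mu^2$, and \eqref{out} gives the upper bound. For the lower bound, let $F=f(P)$.

\emph{Step 1. We have $B(F)=b\sigma(\norm W_2^2+o(1))$.}
For $|\sigma'|\le b$, put $g(\sigma')=\im\int(R_{\sigma'}F)\bar F$. Then $g(0)=B(F)$ and $g(\sigma)=\im\int|P|^{p+1}=0$.

By \eqref{E0} and Lemma \ref{fix}, $\norm{F-A_{\sigma'}W}_{q'}\le C\eta$. Differentiating $R_{\sigma'}A_{\sigma'}W=W$ gives $(\partial_{\sigma'}R_{\sigma'})A_{\sigma'}W=-ibR_{\sigma'}W$. So by \eqref{R},
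\[
g'(\sigma')=-b\langle R_{\sigma'}W,A_{\sigma'}W\rangle+O(b^{-\gamma}\eta).
\]
The error is $o(b)$ by \eqref{expo}. By \eqref{RG}, the bracket equals
\[
\langle\mathcal GW,(1-\Delta)W\rangle+o(1)=\norm W_2^2+o(1).
\]
Integrating $g'$ from $0$ to $\sigma$ proves the claim.

\emph{Step 2. We have $|\int h\chi F|\ge C^{-1}$.}
Since $(r^{d-1}h')'=r^{d-1}Vh$, the function $h$ is positive and increasing on $[0,r_1]$. The quotient $w=h'/h$ satisfies $w(0)=0$ and $w'\le V-w^2$, so $w\le1$. We also have $w<\theta'/\beta$ on $[0,r_1]$. Indeed, at a first point of equality we would have
\[
-Cb\le\theta''/\beta\le w'\le-\tfrac\delta2(\beta^{-2}-1),
\]
which is false for small $b$. Therefore $h(\rho)\le h(z)e^{\sqrt\ell}$, and
\[
h(r)\le h(z)e^{\sqrt\ell}e^{(\theta(r)-\theta(\rho))/\beta}\qquad(\rho\le r\le r_1).
\]
By \eqref{del}, $p\beta-1/\beta$ is bounded below by a positive constant. So \eqref{dec} yields
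\[
\int_{|y|\ge\rho}h\chi|F|\le Ch(z)e^{-(p-1)\sqrt\ell}\int_\rho^\infty e^{-(r-\rho)/C}r^{d-1}dr=o(h(z)).
\]
By \eqref{loc},
\[
\int_{|y|\le\rho}h\,|F-W^p|\le Cb\,\ell^de^{\sqrt\ell}h(z)=o(h(z)).
\]
On the outer half of the ball $B(z\xi_1,1)$ we have $h\ge h(z)$ and $W\ge Q(1)$. Thus $\int_{|y|\le\rho}hW^p\ge h(z)/C$. Since $h(z)\ge1$, the claim follows.

\emph{Step 3.} By Lemma \ref{flux} and Step 2, $B(\chi F)\ge C^{-1}e^{-\pi/b}$. By \eqref{out} and \eqref{del},
\[
B((1-\chi)F)\le Cb^{-\gamma}e^{-p(\pi-8\delta)/b}=o(e^{-\pi/b}).
\]
Since $\sqrt B$ is a seminorm, $B(F)\ge C^{-1}e^{-\pi/b}$. Step 1 now gives $\sigma\ge(Cb)^{-1}e^{-\pi/b}\ge e^{-\pi/b}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $p>p_*$ close to $p_*$, and let
\[
b_-=\frac\pi{2\ln(1/s)},\qquad b_+=\frac{2\pi}{\ln(1/s)} .
\]
The map $c$ is continuous in $(b,t_1,t_2)\in[b_-,b_+]\times[-1,1]^2$. By Lemma \ref{sign}, for each $b$ it has no zero on the boundary of the square, and its Brouwer degree is $1$. By the Leray--Schauder continuation principle \cite{LS}, the set $\{c=0\}$ contains a connected subset that meets both $\{b=b_-\}$ and $\{b=b_+\}$.

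On this subset, Proposition \ref{law} gives $\sigma\le s^{6/\pi}<s$ at $b_-$ and $\sigma\ge s^{1/2}>s$ at $b_+$. So there is a point with $c=0$ and $\sigma=s$. At this point $\Psi=e^{-ib|y|^2/4}P$ is a $G$-invariant solution of \eqref{prof} in $C^2\cap L^q$, and $\norm{P-W}_q\le\eta\le b$. Since $\delta$ in Proposition \ref{law} is arbitrarily small, $b\ln(1/s)\to\pi$. The formula for $z$ follows from \eqref{par}.

Let $\Gamma\supset G$ be the group of isometries preserving $|\Psi|$. Each $O\in\Gamma$ satisfies $\norm{W\circ O-W}_q\le2b$. For small $b$ it must therefore send each $z\xi_j$ to within distance $1$ of some $z\xi_k$. This defines a continuous homomorphism from $\Gamma$ to the permutations of $\Sigma$, whose kernel we call $\Gamma_0$. Every connected subgroup of $\Gamma$ lies in $\Gamma_0$, and so moves $z\xi_1$ and $z\xi_2$ by at most $1$. Hence $\Gamma$ does not contain the rotation group about any point.

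Suppose that $\Sigma$ spans $\R^d$. For large $z$, the permutations above preserve the finitely many distances $|\xi_j-\xi_k|$, so they are induced by elements of $G$. Elements of $\Gamma_0$ move the barycentre $0$ by at most $1$, and their linear parts are within $C/z$ of the identity. The orthogonal group has no small subgroups. Thus $\Gamma_0$ is a bounded group of translations, hence trivial, and $\Gamma=G$.

The assertions $\nabla\Psi\in L^2$ and $\mathcal E(\Psi)=0$ are proved at the end of Section 7.
\end{proof}

\section{Blow-up from Compactly Supported Data}

\noindent We now fix $p$, $b$, $\Psi$ and $\sigma=s$, and let constants depend on them. Li \cite{Li1} proved finite codimensional stability for profiles that have no zeros and obey certain pointwise asymptotics. We follow the same general strategy in a weaker norm, where these hypotheses are not needed.

With $\lambda,t,\tau$ as in \eqref{ss}, put
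\[
\mathcal D_\tau g(y)=e^{-i\tau}\lambda^{\frac2{p-1}}g(\lambda y),\qquad
\tilde S(\tau)=\mathcal D_\tau e^{it\Delta}=e^{-ib|y|^2/4}S(\tau)e^{ib|y|^2/4}.
\]
For $v(\tau)=\mathcal D_\tau u(t)$, Duhamel's formula for \eqref{nls} reads
\begin{equation}\label{duh}
v(\tau)=\tilde S(\tau)v_0+i\int_0^\tau\tilde S(\tau-\tau')f(v(\tau'))\,d\tau'.
\end{equation}
By construction,
\begin{equation}\label{stat}
\Psi=i\int_0^\infty\tilde S(\tau)f(\Psi)\,d\tau .
\end{equation}
Hence $v\equiv\Psi$ solves \eqref{duh} for all $\tau\in\R$.

The kernel in \eqref{disp} is locally integrable, and $f:L^q\to L^{q'}$ is $C^1$ by \eqref{hold}. So solutions of \eqref{duh} that are continuous with values in $L^q$ are unique. Fix a small $\tau_1>0$, and let $\mathcal I$ be $[0,\tau_1]$ or $[-\tau_1,0]$. By the implicit function theorem, \eqref{duh} has a solution in $C(\mathcal I;L^q)$ whenever the free term $\tilde S(\cdot)v_0$ is close to $\tilde S(\cdot)\Psi$ in that space. The solution is a $C^1$ function of the free term.

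If $v_0\in H^1$, this solution is the rescaled $H^1$ solution. Indeed, by the conservation laws, the latter exists as long as its $L^q$ norm stays bounded. In that case
\begin{equation}\label{en}
\mathcal E(v(\tau))=e^{-2b(1-s)\tau}\mathcal E(v_0).
\end{equation}

Let $X\subset L^q$ be the completion of the Schwartz space in the norm
\[
\norm g_X=\sup_{0\le t\le T}\norm{e^{it\Delta}g}_q,\qquad T=\frac1{2b}.
\]
We regard $X$ as a real Banach space. The space $H^1$ embeds continuously in $X$, and $C_c^\infty$ is dense in $X$. We have
\[
e^{it'\Delta}\tilde S(\tau)=\mathcal D_\tau e^{i(t+\lambda^2t')\Delta},\qquad t+\lambda^2T=T,\qquad\norm{\mathcal D_\tau g}_q=\lambda^{\kappa-s}\norm g_q .
\]
Consequently, for $\tau>0$,
\begin{equation}\label{X}
\norm{\tilde S(\tau)}_{X\to X}\le\lambda^{\kappa-s}<1,\qquad\norm{\tilde S(\tau)}_{L^{q'}\to X}\le\lambda^{\kappa-s}t^{-\kappa}.
\end{equation}
By \eqref{stat} and \eqref{X}, $\Psi\in X$. The map $\Phi(v_0)=v(\tau_1)$ is $C^1$ from a neighbourhood of $\Psi$ in $X$ into $X$, and $\Phi(\Psi)=\Psi$.

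\begin{lemma}\label{cpt}
The operator $\Phi'(\Psi)-\tilde S(\tau_1)$ is compact on $X$.
\end{lemma}

\begin{proof}
It suffices to show that
\[
w\mapsto\int_0^{\tau_1}\tilde S(\tau_1-\tau')f'(\Psi)w(\tau')\,d\tau'
\]
is compact from $C([0,\tau_1];L^q)$ to $X$. By \eqref{X}, we may approximate the matrix $f'(\Psi)$ in $L^{q/(p-1)}$ and assume that it is bounded and compactly supported. Let $t_*$ be the time that corresponds to $\tau_1$. In the original variables the integral equals $\mathcal D_{\tau_1}g$, where
\[
g=\int_0^{t_*}e^{i(t_*-t')\Delta}H(t')\,dt'.
\]
For $w$ in the unit ball, $H$ is bounded in $L^\infty_tL^2_x$ and supported in a fixed ball $\mathcal B$.

The local smoothing estimate \cite{CS} states that
\[
\norm{e^{it\Delta}\varphi}_{L^2([0,t_*]\times\mathcal B)}\le C\norm\varphi_{H^{-1/2}}.
\]
By duality, $\norm g_{H^{1/2}}\le C$. Choose $\tilde q>q$ with $\frac d2-\frac d{\tilde q}<1$. The dispersive estimate gives $\norm{e^{it\Delta}g}_{\tilde q}\le C$ for all $t\ge0$.

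Let $\Pi_n$ be a smooth cut-off to frequencies at most $n$. For $t\ge0$, the function $e^{it\Delta}(1-\Pi_n)g$ is $O(n^{-1/2})$ in $L^2$ and bounded in $L^{\tilde q}$. By interpolation, $\mathcal D_{\tau_1}(1-\Pi_n)g\to0$ in $X$, uniformly in $w$. For fixed $n$, the functions $\mathcal D_{\tau_1}\Pi_ng$ form a bounded subset of the Schwartz space, which is relatively compact in $X$. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dyn} and end of the proof of Theorem \ref{main}]
By \eqref{X} and Lemma \ref{cpt}, the essential spectral radius of $\Phi'(\Psi)$ is less than $1$. Choose a larger number $\vartheta<1$ such that the spectrum misses the circle of radius $\vartheta$. The parts of the spectrum inside and outside this circle give a splitting $X=X_-\oplus X_+$, with projections $\pi_\pm$ and $\dim X_+<\infty$.

We apply the strong stable manifold theorem for $C^1$ maps, which does not require invertibility \cite[\S5]{HPS}. It gives a Lipschitz map $\psi$ from a neighbourhood of $0$ in $X_-$ to $X_+$, with $\psi(0)=0$, and with the following property. If $v_0$ is close to $\Psi$ and
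\begin{equation}\label{graph}
\pi_+(v_0-\Psi)=\psi(\pi_-(v_0-\Psi)),
\end{equation}
then $\Phi^n(v_0)$ is defined for all $n$ and converges to $\Psi$.

Approximating a basis of $X_+$ by test functions, we find a linear map $\iota:X_+\to C_c^\infty$ such that $\pi_+\iota$ is the identity and $\pi_-\iota$ has arbitrarily small norm. Take $g\in C_c^\infty$ close to $\Psi$ in $X$. For $v_0=g+\iota a$, equation \eqref{graph} becomes
\[
a=\pi_+(\Psi-g)+\psi\big(\pi_-(g-\Psi)+\pi_-\iota a\big).
\]
The right side is a contraction of a small ball in $X_+$. So \eqref{graph} has a solution $u_0=v_0\in C_c^\infty$.

For these data, $v(\tau)$ exists for all $\tau\ge0$ and converges to $\Psi$ in $L^q$. Thus the $H^1$ solution $u$ exists on $[0,T)$, and $\norm{u(t)}_q=\lambda^{s-\kappa}\norm{v(\tau)}_q\to\infty$. By \eqref{en}, $\mathcal E(v(\tau))\to0$. Hence $\nabla v(\tau)$ is bounded in $L^2$ and converges weakly to $\nabla\Psi$. In particular $\nabla\Psi\in L^2$ and $\mathcal E(\Psi)\le0$.

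For the opposite inequality we go backward in time. Let $g_n=\chi_0(\cdot/n)\Psi\in H^1$, where $\chi_0\in C_c^\infty$ equals $1$ near the origin. By H\"older's inequality, $\norm{\Psi\nabla(\chi_0(\cdot/n))}_2\le Cn^{\kappa-1}$. So $g_n\to\Psi$ in $L^q$ and $\nabla g_n\to\nabla\Psi$ in $L^2$. For bounded $t$ and $g\in H^1$,
\[
\norm{e^{it\Delta}g}_q\le\norm g_q+C\norm{e^{it\Delta}g-g}_{H^1}\le\norm g_q+C\norm{\nabla g}_2 .
\]
Therefore $\tilde S(\cdot)g_n\to\tilde S(\cdot)\Psi$ in $C([-\tau_1,0];L^q)$, and the solutions $v_n$ with data $g_n$ converge to $\Psi$ in the same space. By \eqref{en} and weak lower semicontinuity,
\[
\mathcal E(\Psi)\le\liminf_{n\to\infty}\mathcal E(v_n(-\tau_1))=e^{2b(1-s)\tau_1}\mathcal E(\Psi).
\]
So $\mathcal E(\Psi)\ge0$, and hence $\mathcal E(\Psi)=0$. It follows that $\norm{\nabla v(\tau)}_2\to\norm{\nabla\Psi}_2$, and the weak convergence of $\nabla v(\tau)$ is strong.
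\end{proof}

\end{document}
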